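\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\JJ}{\mathbb J}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathbf B}
\newcommand{\vv}{\mathsf v}
\newcommand{\ee}{\mathsf e}
\newcommand{\CC}{\mathsf C}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\eps}{\varepsilon}
\newcommand{\restr}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}

\title[Besicovitch--Federer theorem along a curve]{Besicovitch--Federer projection theorem for measures along a curve of projections}
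\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_t$ be the orthogonal projection onto the $m$-th osculating plane of a nondegenerate $C^n$ curve in $\R^n$, where $1\le m<n$, and let $\mu$ be any finite Borel measure. We prove that, for almost every $t$, the conditional measures of $\mu$ above the singular part of $\pi_t\mu$ are Dirac masses, while their atoms above the absolutely continuous part add up exactly to the $m$-rectifiable part of $\mu$. Thus Tasso's projection theorem for measures, and with it the classical Besicovitch--Federer theorem, holds along a single curve in the Grassmannian. No transversality is available in this setting. The proof uses decoupling, compensated compactness in a jet space, and an improvement of flatness.
\end{abstract}

\maketitle

\section{Introduction}

Rectifiability can be read off from projections. By the theorem of Besicovitch \cite{Bes} and Federer \cite{Fed}, a set $E\subset\R^n$ with $\HH^m(E)<\infty$ is purely $m$-unrectifiable exactly when its projection onto almost every plane of the Grassmannian $\mathrm{Gr}(n,m)$ is $\HH^m$-null. White \cite{Whi} reduced the general case to the planar one, and Hovila, E.~and M.~J\"arvenp\"a\"a, and Ledrappier \cite{HJJL} extended the theorem to transversal families of maps.

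Tasso \cite[Theorem 1.1]{Tas} removed the Hausdorff measure from the statement. He showed that a finite measure with atomic slices is concentrated on a purely unrectifiable set if and only if almost every projection of it is singular and is injective on a set of full measure. His theorem concerns sets of positive measure in $\mathrm{Gr}(n,m)$, a manifold of dimension $m(n-m)$, or in a transversal family. We show that one parameter is enough, for all $m$ and $n$.

\subsection{Main result}
Let $I\subset\R$ be an open interval. A curve $\gamma\in C^n(I;\R^n)$ is \emph{nondegenerate} if $\det(\gamma,\gamma',\dots,\gamma^{(n-1)})$ never vanishes. For $1\le m<n$, let $\pi_t$ be the orthogonal projection onto
\[
V(t):=\operatorname{span}\{\gamma(t),\gamma'(t),\dots,\gamma^{(m-1)}(t)\}.
\]
For a finite Borel measure $\mu$ on $\R^n$, let $\mu=\mu_{t,y}\otimes\pi_t\mu$ be its disintegration, and let $\mu_{t,y}^{\rm at}$ be the atomic part of $\mu_{t,y}$. Write $\pi_t\mu=(\pi_t\mu)^a+(\pi_t\mu)^s$ for the Lebesgue decomposition on $V(t)$. The \emph{rectifiable part} $\mu_r$ is the largest measure below $\mu$ which is absolutely continuous with respect to $\HH^m$ and concentrated on a countably $m$-rectifiable set.

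\begin{theorem}\label{t:main}
Let $\gamma$ be nondegenerate, let $1\le m<n$, and let $\mu$ be a finite Borel measure on $\R^n$. Then for almost every $t\in I$:
\begin{enumerate}
\item[(i)] $\mu_{t,y}$ is a Dirac mass for $(\pi_t\mu)^s$-a.e.\ $y$;
\item[(ii)] $\displaystyle\int\mu_{t,y}^{\rm at}\,d(\pi_t\mu)^a(y)=\mu_r$.
\end{enumerate}
\end{theorem}

Nothing is assumed about $\mu$. Under the atomicity hypothesis of \cite{Tas}, we obtain the main theorem of that paper along the curve.

\begin{corollary}\label{c:measures}
Let $\Sigma\subset I$ have positive length. Suppose that, for a.e.\ $t\in\Sigma$, the measure $\mu_{t,y}$ is purely atomic for $(\pi_t\mu)^a$-a.e.\ $y$. Then $\mu$ is concentrated on a purely $m$-unrectifiable set if and only if, for a.e.\ $t\in\Sigma$, we have $\pi_t\mu\perp\HH^m$ and $\pi_t$ is injective on a set of full $\mu$-measure.
\end{corollary}

To our knowledge, even the case of sets is new for every $n\ge3$.

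\begin{corollary}\label{c:sets}
Let $E\subset\R^n$ be a Borel set with $\HH^m(E)<\infty$. If $E$ is purely $m$-unrectifiable, then $\HH^m(\pi_tE)=0$ for a.e.\ $t\in I$. Otherwise $\HH^m(\pi_tE)>0$ for a.e.\ $t\in I$.
\end{corollary}

Applying Theorem \ref{t:main} to all rotations of $\gamma$ and using Fubini's theorem, we get (i) and (ii) for almost every plane of $\mathrm{Gr}(n,m)$. Hence it contains \cite[Theorems 1.1 and 1.2]{Tas}. Neither those results nor the classical theorem are used below.

\subsection{Restricted families of projections}
The family $(\pi_t)$ is that of the restricted projection problem, posed in $\R^3$ by F\"assler and Orponen \cite{FO}. Gan, Guo and Wang \cite{GGW} proved that $\dim\pi_tE=\min\{m,\dim E\}$ for almost every $t$. Jeon and Oh \cite{JO} proved that $\HH^m(\pi_tE)>0$ for almost every $t$ if $\dim E>m$; for lines in $\R^3$ this is due to Harris \cite{Har}. See \cite{CSWZ} for further history and for dimension theorems along fractal families. Corollary \ref{c:sets} treats the critical case of finite $\HH^m$-measure.

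For lines and hyperplanes, the hypothesis of Theorem \ref{t:main} is optimal among real-analytic curves in the Grassmannian. Let $m=1$, respectively $m=n-1$. If the lines $V(t)$, respectively $V(t)^\perp$, do not lie in a common hyperplane, then their Wronskian has isolated zeros. Away from those zeros the family is of the above form (for $m=n-1$, pass to the dual curve). If they do lie in a hyperplane, then (ii) fails for a segment orthogonal to it, respectively for a disc inside it.

Tasso asks whether positive Grassmannian measure is needed in order to detect rectifiability by slicing. For $n\ge3$, Theorem \ref{t:main} shows that it is not. We do not answer this question for $n=2$. We also do not treat curves in $\mathrm{Gr}(n,m)$, $1<m<n-1$, which are not osculating.

\subsection{Obstructions to the existing approaches}
For $n\ge3$, no one-parameter family of orthogonal projections is transversal. When $m\ge2$, the fibers through a point sweep out a null set, so a measure cannot be disintegrated along them. Such a radial disintegration underlies the estimates of conical densities in \cite{Fed,HJJL,Tas}. On the other hand, the estimates of \cite{GGW,JO} leave a small power of room in the dimension, and so cannot distinguish rectifiable from unrectifiable sets.

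\subsection{Idea of the proof}
As in \cite{KOV}, we associate with $x\in\R^n$ the function $\langle x,\gamma(\cdot)\rangle$. Then $\pi_tx$ is its $(m-1)$-jet at time $t$, and $\mu$ becomes a fluid moving in the jet space. Near an atom above $(\pi_t\mu)^a$, this fluid has almost constant density, and almost a single velocity $\vv$ at each point.

The first task is to show that, if the trajectories are almost straight, then $\vv$ is almost constant. No bound on $\vv$ is available. We use the method of Murat and Tartar \cite{Mur,Tar}. The missing ellipticity is supplied by decoupling, used in the manner of \cite{PS,BD,KLO,GGW}. In the limit, $1/(\vv-z)$ solves a Cauchy--Riemann type equation for every non-real $z$, and this forces $\vv$ to be constant.

Fast trajectories need not be straight, but they spend only a small part of their time turning. An iteration in the style of De Giorgi and John--Nirenberg exploits this to give moment bounds. A Liouville theorem for Wronskians then gives an improvement of flatness, and iterating the latter produces a Lipschitz graph.

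\subsection{Organization of the paper}
Section \ref{s:pre} sets up the jet space and quotes two results. Section \ref{s:inj} proves Theorem \ref{t:main}(i). Almost straight flows are studied in Section \ref{s:cc}, and the improvement of flatness is proved in Section \ref{s:flat}. Section \ref{s:end} proves Theorem \ref{t:main}(ii) and the corollaries.

\section{Notation and Preliminaries}\label{s:pre}

Put $k:=n-m$ and $d:=1+m(m+1)/2$. We write $|\cdot|$ for the maximum norm of a vector and for the Lebesgue measure of a set, $\|\sigma\|$ for the total variation of a measure, and $f\sigma$ for its image under a map $f$.

\subsection{The jet space}
Let $\JJ:=\R\times\R^m$, with points $w=(t,y)$ and Lebesgue measure $\LL$, and let $\BB_\sigma:=(-\sigma,\sigma)^{m+1}$. For a function $Q$ of one variable put
\begin{gather*}
J_tQ:=(Q^{(m-1)}(t),\dots,Q(t)),\qquad Z_tQ:=(Q^{(m)}(t),\dots,Q^{(n-1)}(t)),\\
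c_Q(t):=(t,J_tQ),\qquad v_Q:=Q^{(m)}.
\end{gather*}
Then $c_Q'=X+v_QY$, where
\[
X:=\partial_t+\sum_{i=2}^m y_{i-1}\partial_{y_i},\qquad Y:=\partial_{y_1}.
\]
We write $\nabla\psi:=(X\psi,Y\psi)$ and $\dv(u,\tilde u):=Xu+Y\tilde u$. Let $E_t$ be the linear map with $E_tJ_0P=J_tP$ for polynomials $P$ of degree less than $m$. It preserves volume, and $|E_ty|\le e^{|t|}|y|$.

The fields $X,Y$ are the left-invariant generators of a Carnot group structure on $\JJ$. Left translations act on $Q$ by shifting time and adding a polynomial of degree less than $m$. The dilations $(t,y_i)\mapsto(st,s^iy_i)$ act by $Q\mapsto s^mQ(\cdot/s)$. Balls in $\JJ$ are Carnot--Carath\'eodory balls; a ball of radius $s$ has measure $cs^d$. Group mollification commutes with $X$ and $Y$. We use two standard consequences of the Poincar\'e inequality \cite{HK}: Morrey's embedding for exponents above $d$, and
\begin{equation}\label{e:haj}
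|\psi(w)-\psi(w')|\le C\operatorname{dist}(w,w')\bigl(\mathcal M|\nabla\psi|(w)+\mathcal M|\nabla\psi|(w')\bigr),
\end{equation}
where $\mathcal M$ is the maximal operator.

\subsection{Flows}
A \emph{trajectory} is a $C^{m+1}$ function on a fixed compact interval containing all times under consideration. If $\nu$ is a finite measure on trajectories, its \emph{occupation measure} on an interval $H$ is the image of $\nu\otimes\LL^1\restr H$ under $(Q,t)\mapsto c_Q(t)$. A \emph{passage} of $Q$ through a bounded open set $O\subset\JJ$ is a connected component of $c_Q^{-1}(O)$.

\begin{definition}
A \emph{flow} in $O$ is a triple $(\nu,A,\vv)$. Here $\nu$ is a finite measure on trajectories, $A$ is a Borel set of pairs $(Q,t)$ whose section at each $Q$ is a union of passages, and $\vv\colon O\to\R$ is Borel. For a function $\phi(Q,t)$, let $[\phi]$ be the image of $\phi\mathbf 1_A\,\nu\otimes\LL^1$ under $(Q,t)\mapsto c_Q(t)$. The \emph{defect} of the flow is the measure
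\[
\ee:=\bigl|[1]-\LL\restr O\bigr|+\bigl[\mathbf 1_{\{v_Q(t)\ne\vv(c_Q(t))\}}\bigr].
\]
\end{definition}

We abbreviate $v=v_Q(t)$. For bounded $f$, and for $\phi$ of class $C^1$ in $t$ with $\phi$, $v\phi$, $\partial_t\phi$ bounded on $A$, we have
\begin{equation}\label{e:transport}
\bigl\|[f(v)]-f(\vv)\LL\restr O\bigr\|\le2\|f\|_\infty\ee(O),\qquad X[\phi]+Y[v\phi]=[\partial_t\phi]\quad\text{in }O.
\end{equation}
The second formula follows by integrating by parts on each passage.

\subsection{Projections as jets}\label{ss:jets}
Theorem \ref{t:main} is local in $t$, so we assume that $I$ is bounded and that $\gamma$ is nondegenerate near $\bar I$. Put $P_x:=\langle x,\gamma(\cdot)\rangle$, $J_tx:=J_tP_x$, and $c(x,t):=(t,J_tx)$. The maps $J_t$ and $\pi_t$ differ by a linear isomorphism, and we work with $J_t$. By nondegeneracy, all the $P_x$ solve one linear equation
\begin{equation}\label{e:ode}
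P^{(n)}=\sum_{i<n}\omega_i(t)P^{(i)}
\end{equation}
with bounded coefficients, and $x$ is determined by $(J_tP_x,Z_tP_x)$.

Let $\bmu:=\mu\otimes\LL^1\restr I$. Let $g$ be the density of the absolutely continuous part of $c\bmu$, and let $\mathcal N$ be an $\LL$-null Borel set carrying its singular part. Disintegrate $\bmu$ with respect to $c$. For a.e.\ $t$, these objects restrict to the Lebesgue decomposition of $J_t\mu$ and to the disintegration $(\mu_{t,y})_y$. Set
\[
\mathcal A(\mu):=\{(x,t): c(x,t)\notin\mathcal N,\ \mu_{c(x,t)}(\{x\})>0\}.
\]
We denote sections of a set $G\subset\R^n\times I$ by $G_t$ and $G^x$. The left-hand side of Theorem \ref{t:main}(ii) is $\mu\restr\mathcal A(\mu)_t$. The conditional measures of a restriction of $\mu$ are normalized restrictions of those of $\mu$. Hence, up to $(\mu\restr B)\otimes\LL^1$-null sets,
\begin{equation}\label{e:local}
\mathcal A(\mu\restr B)=\mathcal A(\mu)\cap(B\times I)\qquad\text{for every Borel set }B.
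\end{equation}

\subsection{Two results from the literature}
The first is due to De Philippis, Marchese, Merlo, Pinamonti and Rindler.

\begin{theorem}[\cite{DMMPR}]\label{t:pansu}
Let $\nu_1,\nu_2$ be finite measures on bounded sets of trajectories, and let $b_1<b_2$. Suppose that $v_Q\le b_1$ on $H$ for $\nu_1$-a.e.\ $Q$, and $v_Q\ge b_2$ on $H$ for $\nu_2$-a.e.\ $Q$. Then every measure $\lambda$ dominated by both occupation measures on $H$ satisfies $\lambda\ll\LL$.
\end{theorem}

Indeed, the decomposability bundle of $\lambda$ is a homogeneous subgroup containing the tangent directions of both families of curves, so it is all of $\JJ$. By \cite[Theorem 1.2]{DMMPR}, every Lipschitz function is then Pansu differentiable $\lambda$-a.e. By \cite[Theorem 1.1]{DMMPR}, this implies $\lambda\ll\LL$.

The second is the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}; see \cite{GLYZ} for this formulation.

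\begin{theorem}
Let $\mathsf m(\tau)=(\tau,\dots,\tau^j)$ and let $K$ be a power of $2$. For $1\le r\le K$, let $f_r$ have Fourier support in
$\{\mathsf m(r/K)+\sum_{i=1}^j\lambda_i\mathsf m^{(i)}(r/K):|\lambda_i|\le C_0K^{-i}\}$.
Then, for every $\eta>0$,
\[
\Bigl\|\sum_r f_r\Bigr\|_{j(j+1)}\le C_{\eta,C_0}K^\eta\Bigl(\sum_r\|f_r\|_{j(j+1)}^2\Bigr)^{1/2}.
\]
\end{theorem}

Use H\"older's inequality, insert smooth multipliers adapted to these boxes, and interpolate with $L^\infty$. This gives, for $p\ge j(j+1)$,
\begin{equation}\label{e:dec}
\Bigl\|\frac1K\sum_r f_r\Bigr\|_p\le C_\eta K^{\eta-\frac{j(j+1)}{2p}}\Bigl(\frac1K\sum_r\|f_r\|_p^p\Bigr)^{1/p}.
\end{equation}
By Fubini's theorem, \eqref{e:dec} also holds in more variables, provided that some linear surjection onto $\R^j$ maps the spectrum of each $f_r$ into the $O(K^{-j})$-neighborhood of $\mathsf m([\frac{r-1}K,\frac rK])$.

\section{The Injective Projection Property}\label{s:inj}

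\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Let $\sigma:=\bmu\restr c^{-1}(\mathcal N)$. For $m\le j\le n$, let $c^j$ be the map $c$ with $j$ in place of $m$. The measure $c^j\sigma$ is singular, since its image under a coordinate projection is carried by $\mathcal N$.

We claim that, for $m\le j<n$, the value $P_x^{(j)}(t)$ is $\sigma$-a.e.\ a function of $c^j(x,t)$. Suppose not. Using countable bases, we find an interval $H$, balls $B_1,B_2\subset\R^n$ and numbers $b_1<b_2$ with the following properties: $P_x^{(j)}(t)\le b_1$ on $B_1\times H$, $P_x^{(j)}(t)\ge b_2$ on $B_2\times H$, and the minimum $\lambda$ of the two measures $c^j(\sigma\restr(B_i\times H))$ is nonzero. This measure is singular, and it is dominated by the occupation measures of $\mu\restr B_1$ and $\mu\restr B_2$. This contradicts Theorem \ref{t:pansu}, applied with $j$ in place of $m$.

By induction, the injective map $c^n$ is $\sigma$-a.e.\ a function of $c^m=c$. This is (i).
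\end{proof}

\section{Rigidity of Almost Straight Flows}\label{s:cc}

All Fourier multipliers act in the variable $y$, and we often identify them with their symbols. We begin with a smoothing estimate.

\begin{lemma}\label{l:smooth}
Let $m\ge2$, $p=m(m+1)$ and $q=p/(p-1)$. Let $a\in C_c^\infty(\R^m)$ vanish near the $\xi_1$-axis, and put $a_l(\xi):=a(2^{-l}\xi_1,\dots,2^{-ml}\xi_m)$. There are $\alpha,\beta\in(0,1)$ with the following property. Let $H$ be an interval with $1\le2^l|H|\le2^{\beta l}$. Let $\nu$ be a finite measure on trajectories with $|v_Q|,|v_Q'|\le M$ on $H$, and suppose that $J_{t_0}\nu$ has density $f$ for some $t_0\in H$. Then
\[
\|a_l(D)J_t\nu\|_{L^q(H\times\R^m)}\le C_{a,M}\,(2^l|H|)^{-\alpha}\,|H|^{1/q}\|f\|_q.
\]
\end{lemma}

\begin{proof}
Take $\alpha=1/(3p)$ and $1/\beta=(m+1)^2+1$. After a translation and a dilation, we have $t_0=0$, the symbol is $a$, $|H|=L\ge1$, and $|v_Q'|\le ML^{-1/\beta}$.

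\emph{Step 1: Polynomials.} Parametrize the polynomials $Q$ of degree at most $m$ by $(y,v)=(J_0Q,v_Q)$. If $\nu$ is concentrated on them, the lemma follows by duality from
\begin{equation}\label{e:max}
\Bigl\|\sup_{|v|\le M}\Bigl|\fint_H(a(-D)g_t)(J_tQ)\,dt\Bigr|\Bigr\|_{L^p_y}\le CL^{-\alpha}\mathcal G,\qquad\mathcal G:=\Bigl(\fint_H\|g_t\|_p^p\,dt\Bigr)^{1/p}.
\end{equation}
Let $K$ be a large power of $2$, fixed below. Extending $g$ by zero, we may assume that $L$ is a power of $K$. By partitions of unity in $\xi_2,\dots,\xi_m$, split $a(-\xi)$ into $O_K(\log^m(2L))$ symbols $\tilde a$ whose kernels are uniformly bounded in $L^1$. We arrange that, on the support of $\tilde a$ and for each $i\ge2$,
\[
\text{either}\quad|\xi_i|\le b_i:=L^{-m},\qquad\text{or}\quad|\xi_i-\bar\xi_i|\le K^{-m}b_i\ \text{ with }b_i:=|\bar\xi_i|,
\]
where $\bar\xi_i$ is a constant. The assumptions on $a$ give $\max_{i\ge2}b_i\simeq1$. Put $b_0=b_1=1$ and $\Lambda(T):=\max_{i\ge2}b_iT^i$.

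Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-M,M]$ and spectrum in $[-1,1]$, and set $F_t(Q):=\chi(v)(\tilde a(D)g_t)(J_tQ)$. Since $y\mapsto J_tQ$ preserves volume, $\|F_t\|_p\le C\|g_t\|_p$. The spectrum of $F_t$ consists of functionals $\ell(Q)=\sum_{i=0}^m\xi_iQ^{(m-i)}(t)$ with $|\xi_0|\le1$ and $(\xi_1,\dots,\xi_m)\in\operatorname{spt}\tilde a$. We identify $\ell$ with the polynomial
\begin{equation}\label{e:freq}
\tau\longmapsto\ell\Bigl(\frac{(\cdot-\tau)^m}{m!}\Bigr)=\sum_{i=0}^m\xi_i\frac{(t-\tau)^i}{i!}.
\end{equation}

For $T\in\{1,K,\dots,L\}$, divide $H$ into intervals $W$ of length $T$, and let $\mathcal I(T)^p$ be the average over $W$ of $\|\fint_WF_t\,dt\|_p^p$. Then $\mathcal I(1)\le C\mathcal G$ and $\mathcal I(T)\le\mathcal I(T/K)$. Call $T\ge K$ \emph{dominated} if there is $j$ such that $b_iT^i\le K^{-m}b_jT^j$ for all $i\in\{0,\dots,m\}\setminus\{j\}$. The ratio of any two of these monomials changes by a factor of at least $K$ at each step. Hence all but $O_m(1)$ values of $T$ are dominated.

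Let $T$ be dominated. For large $K$ we must have $j\ge2$, and $\xi_j$ must satisfy the second alternative above. On $W=[t_W,t_W+T]$ substitute $t=t_W+Tt'$ and $\tau=t_W+T\tau'$, and divide \eqref{e:freq} by $\bar\xi_jT^j/j!$. The result is $(t'-\tau')^j$, up to an error $O(K^{-m})$ in each coefficient. The coefficients of $1,\tau',\dots,\tau'^{\,j-1}$ in $(t'-\tau')^j$ are nonzero multiples of $t'^{\,j},\dots,t'$. Thus \eqref{e:dec} applies to the $K$ children of $W$. Since $j(j+1)/2\ge j+1$, we obtain
\[
\mathcal I(T)\le C_\eta K^{\eta-(j+1)/p}\,\mathcal I(T/K),\qquad\text{while}\quad\Lambda(T)\le K^j\Lambda(T/K).
\]
Choose $\eta=1/(4p)$, and then $K$ with $C_\eta\le K^\eta$. Then $\Lambda^{1/p}\mathcal I$ gains a factor $K^{-1/(2p)}$ at each dominated step, and loses at most $K^{m/p}$ at any other step. Therefore $\Lambda(L)^{1/p}\mathcal I(L)\le CL^{-1/(2p)}\mathcal G$.

The frequency dual to $v$ is the value of \eqref{e:freq} at $\tau=0$, which is $O(\Lambda(L))$. By Bernstein's inequality in $v$, the contribution of $\tilde a$ to \eqref{e:max} is at most $C\Lambda(L)^{1/p}\mathcal I(L)$. Summing over $\tilde a$ proves \eqref{e:max}.

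\emph{Step 2: General trajectories.} Let $Q_0$ be the Taylor polynomial of $Q$ of degree $m$ at $0$. On $H$ we have $|J_tQ-J_tQ_0|\le CL^{m+1-1/\beta}$ and $|J_tQ_0-E_tJ_0Q|\le CL^m$. So the kernel $\check a$ of $a(D)$ satisfies
\[
|\check a(y-J_tQ)-\check a(y-J_tQ_0)|\le CL^{(m+1)^2-1/\beta}(1+|y-E_tJ_0Q|)^{-m-1}.
\]
By Young's inequality, replacing $Q$ by $Q_0$ changes $a(D)J_t\nu$ by at most $CL^{-1}\|f\|_q$ in $L^q(\R^m)$.
\end{proof}

Fix an even $\varphi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For $0<\theta\le1/2$ define
\[
S_l(\xi):=\prod_{i=1}^m\varphi(2^{-il}\xi_i),\qquad\Pi(\xi):=\prod_{i=2}^m\varphi\Bigl(\frac{\xi_i}{\theta^{i-1}\xi_1^i}\Bigr),
\]
with $\Pi=1$ if $m=1$. The symbol $\Pi$ extends smoothly to $\R^m\setminus\{0\}$ and is invariant under $\xi_i\mapsto s^i\xi_i$. Hence it is bounded on $L^4$ and of weak type $(1,1)$ \cite{FR}. Call a bounded sequence $(u_j)$ in $L^2(\JJ)$ \emph{non-resonant} if, for every $\theta$,
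\[
\lim_{l\to\infty}\limsup_{j\to\infty}\|(1-\Pi)(1-S_l)u_j\|_2=0.
\]
This property is preserved by linear combinations, by subtracting a fixed $L^2$ function, and by multiplying by a bounded function of $t$.

\begin{lemma}\label{l:nonres}
Let $H$ be an interval of dyadic length. Let $\rho_j$ be the occupation measures on $H$ of measures $\nu_j$ on trajectories with $|v_Q|,|v_Q'|\le M$. Suppose that $\|\rho_j-u_j\LL\|\to0$, where $\|u_j\|_1+\|u_j\|_\infty\le M$. Then $(u_j)$ is non-resonant.
\end{lemma}

\begin{proof}
We may assume $m\ge2$. We omit the index $j$ from $\nu$ and $\rho$. There is a Borel set $\mathcal E$ such that $\rho\le2M\LL$ off $\mathcal E$ and $\rho(\mathcal E)\le2\|\rho-u_j\LL\|$. Call $t$ \emph{bad} for $Q$ if $c_Q(t)\in\mathcal E$. The \emph{stopping intervals} of $Q$ are the maximal dyadic subintervals of $H$ in which more than half of the times are bad. They cover almost all bad times. Let $\sigma_i$ be the part of $\rho$ coming from stopping intervals of length $2^{-i}$. Then
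\[
\eps_j:=\sum_i\|\sigma_i\|\le2\rho(\mathcal E)\to0.
\]
The measure $u:=\rho-\sum_i\sigma_i$ has density at most $2M$, and $\|u-u_j\|_2\to0$. So it suffices to estimate $u$.

The symbols $a_l:=(1-\Pi)(S_l-S_{l-1})$ are as in Lemma \ref{l:smooth}. Let $W\subset H$ satisfy $1\le2^l|W|\le2^{\beta l}$, and let $\nu'\le\nu$ be concentrated on trajectories for which at most half of $W$ is bad. Then $\nu'=\fint_W\nu'_{t_0}\,dt_0$, where $\nu'_{t_0}\le2\nu'$ is concentrated on trajectories for which $t_0$ is not bad. For a.e.\ $t_0$ the density of $J_{t_0}\nu'_{t_0}$ is at most $4M$. Lemma \ref{l:smooth} gives
\begin{equation}\label{e:window}
\|a_l(D)J_t\nu'\|_{L^q(W\times\R^m)}\le C(2^l|W|)^{-\alpha}(|W|\,\|\nu'\|)^{1/q}.
\end{equation}

Let $l$ be large and put $i(l):=\lceil(1-\beta)l\rceil$. We apply \eqref{e:window} in two ways. On each interval of length $2^{-i(l)}$, we apply it to the trajectories for which that interval lies in no stopping interval. For $i(l)<i\le l$, on the parent of each interval of length $2^{-i}$, we apply it to the trajectories for which that interval is a stopping interval. Summing $q$-th powers over intervals of equal length, we find that $f_l:=a_l(D)(\rho-\sum_{i\le l}\sigma_i)$ satisfies
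\[
\|f_l\|_q\le C2^{-\alpha\beta l}+C\sum_{i\le l}2^{-\alpha(l-i)}\|\sigma_i\|^{1/q}.
\]
The spectra of the $f_l$ lie in dyadic annuli for our dilations. By interpolation between $L^1$ and $L^2$, followed by Young's inequality for sequences,
\[
\Bigl\|\sum_{l_0<l\le l_1}f_l\Bigr\|_q\le C\Bigl(\sum_{l>l_0}\|f_l\|_q^q\Bigr)^{1/q}\le C\bigl(2^{-\alpha\beta l_0}+\eps_j^{1/q}\bigr).
\]
Finally,
\[
(1-\Pi)(S_{l_1}-S_{l_0})u=\sum_{l_0<l\le l_1}f_l-(1-\Pi)\sum_{i>l_0}(S_{\min\{l_1,i-1\}}-S_{l_0})\sigma_i.
\]
The last term is $O(\eps_j)$ in weak $L^1$, and the left-hand side is bounded in $L^4$. Since $q<2$, integrating the distribution function shows that the left-hand side is small in $L^2$ when $l_0$ and $j$ are large, uniformly in $l_1$. Let $l_1\to\infty$.
\end{proof}

The next statement is a div--curl lemma. Let $\|\cdot\|_*$ be the norm dual to $\|\psi\|_\infty+\|\nabla\psi\|_\infty$.

\begin{lemma}\label{l:divcurl}
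Let $U_j=(u_j,\tilde u_j)$ and $F_j=(f_j,\tilde f_j)$ be uniformly bounded, supported in a fixed compact set, and weakly* convergent to $0$. Suppose that $\|\dv U_j\|_*+\|\dv F_j\|_*\to0$, and that $(u_j)$ and $(\tilde u_j)$ are non-resonant. Then $\int(u_j\tilde f_j-\tilde u_jf_j)\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Truncation.} Let $\mathsf H:=\{\psi\in L^2:\nabla\psi\in L^2\}$, in which test functions are dense. We show that both divergences tend to $0$ in $\mathsf H^*$, using Lipschitz truncation as in \cite{AF}. Let $\psi$ be a test function with $\|\psi\|_{\mathsf H}\le1$. By \eqref{e:haj}, it coincides on $\{\mathcal M(|\psi|+|\nabla\psi|)\le\lambda\}$ with a function $\psi^\lambda$ satisfying $|\psi^\lambda|+|\nabla\psi^\lambda|\le C\lambda$. The complement of this set has measure at most $C\lambda^{-2}$, so $\|\nabla(\psi-\psi^\lambda)\|_1\le C/\lambda$. Thus $|\int U_j\cdot\nabla\psi|\le C/\lambda+C\lambda\|\dv U_j\|_*$, and likewise for $F_j$. This proves the claim. In particular,
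\[
\dv U_j=e_j^0+Xe_j^1+Ye_j^2\qquad\text{with }e_j^i\to0\text{ in }L^2.
\]

\emph{Step 2: Low frequencies.} Let $\chi\in C_c^\infty(\R^m)$. The function $t\mapsto\int u_j\chi\,dy$ tends weakly to $0$. Its derivative is the sum of a uniformly bounded function and a term tending to $0$ in $H^{-1}(\R)$. Hence it tends to $0$ in $L^2(\R)$. Taking $\chi=e^{-\mathrm i\xi\cdot y}$ on the supports and using dominated convergence in $\xi$, we get $S_lu_j\to0$ in $L^2$ for each $l$. In the same way, $S_lf_j\to0$.

\emph{Step 3: High frequencies.} On the Fourier side $X=\partial_t-\mathcal D$, where $\mathcal D:=\sum_{i<m}\xi_{i+1}\partial_{\xi_i}$. Put $\mathcal P:=\Pi(1-S_l)$ and $b:=\mathcal P/(\mathrm i\xi_1)$, which is a bounded smooth symbol. We claim that $|\mathcal Db|\le C\theta$, with $C$ independent of $\theta$ and $l$. Indeed, with $\zeta_i:=\xi_i/(\theta^{i-1}\xi_1^i)$ and $\zeta_{m+1}:=0$,
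\[
\mathcal D\zeta_i=\theta\xi_1(\zeta_{i+1}-i\zeta_i\zeta_2),\qquad\mathcal D\xi_1=\theta\xi_1^2\zeta_2.
\]
On the support of $\Pi$ we have $|\zeta_i|\le2$ and $|\mathcal DS_l|\le C\theta|\xi_1|$. The claim follows.

Set $\psi_j:=b(D)(u_j-e_j^1)$. Then, in $L^2$,
\[
Y\psi_j=\mathcal Pu_j+o(1),\qquad X\psi_j=-\mathcal P\tilde u_j+o(1)+O(\theta).
\]
So $\psi_j$ is bounded in $\mathsf H$, and testing $\dv F_j$ against it gives
\[
\limsup_j\Bigl|\int(\tilde f_j\,\mathcal Pu_j-f_j\,\mathcal P\tilde u_j)\Bigr|\le C\theta.
\]
Now write $1=\mathcal P+S_l+(1-\Pi)(1-S_l)$. The contribution of $S_l$ is $\int(\tilde f_jS_lu_j-\tilde u_jS_lf_j)$, which tends to $0$ by Step 2. The last contribution is controlled by non-resonance. Let $j\to\infty$, then $l\to\infty$, then $\theta\to0$.
\end{proof}

From now on $\Phi(v):=1/(v-\mathrm i)$ and $\Phi(\infty):=0$. This is a continuous injection of $\R\cup\{\infty\}$ into $\mathbb C$.

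\begin{proposition}\label{p:straight}
For every $\kappa>0$ there is $\delta_\kappa>0$ with the following property. Suppose that a flow in a ball $B$ of radius $s$ satisfies
\[
\ee(B)\le\delta_\kappa|B|\qquad\text{and}\qquad s|v'|\le\delta_\kappa(1+v^2)\quad\text{on }A.
\]
Then $\fint_B|\Phi(\vv)-\zeta|\le\kappa$ for some $\zeta\in\mathbb C$. In particular, if $|\vv|\le1$ on half of $B$, then $|B\cap\{|\vv|>2\}|\le C\kappa|B|$.
\end{proposition}

\begin{proof}
By invariance, let $B$ be the unit ball. Consider flows $(\nu_j,A_j,\vv_j)$ satisfying the hypotheses with $\delta_j\to0$. We show that, along a subsequence, $\Phi(\vv_j)$ converges to a constant in $L^1(B)$. Pass to a subsequence generating a Young measure on $\R\cup\{\infty\}$, and write $\langle\cdot\rangle$ for its averages. Since $|\Phi'|=1/(1+v^2)$, formula \eqref{e:transport} shows that the bounded fields $F_j:=(\Phi(\vv_j),\vv_j\Phi(\vv_j))$ satisfy $\|\dv F_j\|_*\to0$ on test functions supported in $B$.

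\emph{Step 1: A commutation relation.} Let $\phi\colon\R\to[0,1]$ be continuous with support in $[-M,M]$. We claim that
\begin{equation}\label{e:comm}
\langle\phi\rangle\langle v\Phi\rangle=\langle v\phi\rangle\langle\Phi\rangle\qquad\text{a.e.\ in }B.
\end{equation}
Fix $w_0=(t_0,y_0)\in B$ and $r>0$ with $w_0+\BB_{4r}\subset B$. Let $H$ be an interval of dyadic length centered at $t_0$, so short that a curve $c_Q$ in $B$ with $|v_Q|\le M+1$ moves by less than $r/2$ during $H$. On passages in $A_j$, the function $\arctan v_Q$ is $\delta_j$-Lipschitz. Consequently, for large $j$, if $(Q,t)\in A_j$, $t\in H$, $|J_tQ-y_0|<r$ and $|v_Q(t)|\le M$, then this passage contains $H$, and $|v_Q'|\le C\delta_j$ on $H$.

Restrict $\nu_j$ to $\{Q:(Q,t_0)\in A_j,\ |J_{t_0}Q-y_0|<r\}$ and multiply it by $\phi(v_Q(t_0))$. Call the result $\nu_j'$. Let $\rho_j$ and $\tilde\rho_j$ be the occupation measures on $H$ of $\nu_j'$ and $v_Q(t_0)\nu_j'$. They have bounded densities $u_j$ and $\tilde u_j$ with respect to $[1]$, which we take to vanish outside $B\cap(H\times\R^m)$. Hence $\|\rho_j-u_j\LL\|+\|\tilde\rho_j-\tilde u_j\LL\|\to0$. The field $U_j:=(u_j,\tilde u_j)$ has three properties.
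\begin{itemize}
\item By \eqref{e:transport}, $\|\dv U_j\|_*\to0$ on test functions supported in $H\times\R^m$.
\item By Lemma \ref{l:nonres}, applied to $\nu_j'$ and $(M+v_Q(t_0))\nu_j'$, both components are non-resonant.
\item On $O:=H\times\{|y-y_0|<r/2\}$, we have $U_j-(\phi(\vv_j),\vv_j\phi(\vv_j))\to0$ in $L^1$.
\end{itemize}
Let $U$ and $F$ be weak* limits of $U_j$ and $F_j$. Take $\chi\in C_c^\infty(O)$, and $\chi_0\in C_c^\infty(H)$ with $\chi_0\chi=\chi$. Lemma \ref{l:divcurl} applies to $\chi_0(U_j-U)$ and $\chi(F_j-F)$: the terms containing derivatives of the cutoffs tend to $0$ in $\|\cdot\|_*$ by the Arzel\`a--Ascoli theorem. This gives \eqref{e:comm} in $O$, and $w_0$ was arbitrary.

\emph{Step 2: Strong convergence.} Since $v\Phi=1+\mathrm i\Phi$, relation \eqref{e:comm} reads
\[
\bigl\langle\phi(v)\bigl(1-(v-\mathrm i)\langle\Phi\rangle\bigr)\bigr\rangle=0.
\]
Let $\phi$ run through a countable dense family. At almost every point, every finite $v$ in the support of the Young measure satisfies $\Phi(v)=\langle\Phi\rangle$. So there is at most one such $v$. If there is one, it has full mass, because $\Phi(v)\ne0=\Phi(\infty)$. Thus the Young measure is a Dirac mass, and $\vv_j$ converges in measure to some $\vv\colon B\to\R\cup\{\infty\}$.

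\emph{Step 3: The limit is constant.} For $\operatorname{Im}z>0$ put $\psi_z:=1/(\vv-z)$. Apply \eqref{e:transport} with the weight $1/(v-z)$, and use $v/(v-z)=1+z/(v-z)$. In the limit,
\[
(X+zY)\psi_z=0.
\]
By group mollification, the square of a bounded solution of this equation is again a solution. So $(X+zY)\psi_z^2=0$. On the other hand, differentiating the equation in $z$ gives $(X+zY)\psi_z^2=-Y\psi_z$. Hence $Y\psi_z=X\psi_z=0$. Since $X$ and $Y$ generate the Lie algebra and $B$ is connected, $\psi_{\mathrm i}=\Phi(\vv)$ is constant.

The last assertion of the proposition holds because $|\Phi|\ge1/\sqrt2$ on $[-1,1]$, while $|\Phi|\le1/\sqrt5$ outside $[-2,2]$.
\end{proof}

\section{Improvement of Flatness}\label{s:flat}

In this section $p_0:=2d+2$, and constants depend only on $n$ unless indicated. We start with a Liouville theorem.

\begin{lemma}\label{l:liouville}
There are $\eta_0>0$ and $r_*\in(0,1/4)$ with the following property. Let $a=(a_0,\dots,a_{k-1})$ satisfy $\|a\|_{L^{p_0}(\BB_{1/3})}\le\eta_0$ and, with $a_k:=0$,
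\begin{equation}\label{e:system}
Ya_0=0,\qquad Xa_i+Y(a_0a_i)=a_{i+1}\quad(0\le i<k)\qquad\text{in }\BB_{1/3}.
\end{equation}
Then there is a polynomial $\bar Q$ of degree less than $n$ such that $a(t,y)=Z_t\bar Q$ on $\BB_{r_*}$ and $|Z_0\bar Q|\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: Continuity.} The commutator $[Y,X]$ commutes with $Y$. So if $Y^{i+1}a_i=0$, then \eqref{e:system} gives $Y^{i+2}a_{i+1}=0$. Thus each $a_i$ is a polynomial in $y_1$ of degree at most $i$. It follows that $Ya_i$ is $O(\eta_0)$ in $L^{p_0}$, and that $Xa_i=a_{i+1}-a_0Ya_i$ is $O(\eta_0)$ in $L^{p_0/2}$. By Morrey's embedding, $a$ is continuous and $O(\eta_0)$ on $\BB_{1/4}$. The same then holds for $Ya$, since $a$ is polynomial in $y_1$, and therefore for $Xa$.

For $w=(t,y)$, let $F(w)$ be the polynomial of degree less than $n$ with $J_tF(w)=y$ and $Z_tF(w)=a(w)$. By Peano's theorem, an integral curve of $X+a_0Y$ passes through $w$. The chain rule holds along it, by mollification, and gives $da_i/dt=a_{i+1}$. So this curve is $c_{F(w)}$, and $F$ is constant on it. With $f:=F(0,\cdot)$, we conclude that
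\begin{equation}\label{e:graph}
F(w)=f(J_0F(w))
\end{equation}
for $w$ in a fixed neighborhood of the origin. In the rest of the proof, $t$, $y$ and $u$ range in fixed small neighborhoods of $0$.

\emph{Step 2: $f$ is Lipschitz.} The smooth curve $u\mapsto F(t,J_tf(y)+ue_1)$ starts at $f(y)$, and it lies in the image of $f$ by \eqref{e:graph}. Its derivative $P$ satisfies
\begin{equation}\label{e:tangent}
J_tP=e_1,\qquad P^{(m)}(t)=0,\qquad|Z_tP|\le C\eta_0.
\end{equation}
In particular $P$ is bounded, and $J_0P=E_{-t}e_1+O(\eta_0)$. Fix distinct small times $t_1,\dots,t_m$. The vectors $E_{-t_i}e_1$ form a basis of $\R^m$, because the polynomials $(\cdot-t_i)^{m-1}$ are linearly independent.

Given $y$ and $y'$, write $y'-y=\sum_iu_iE_{-t_i}e_1$. Starting from $f(y)$, follow the above curves for $t_1,\dots,t_m$ in turn, with increments $u_1,\dots,u_m$. We arrive at a point $f(y'')$ with
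\[
|f(y'')-f(y)|\le C|y'-y|,\qquad|y''-y'|\le C\eta_0|y'-y|\le\tfrac12|y'-y|.
\]
Iterating, and using the continuity of $f$, we get $|f(y')-f(y)|\le C|y'-y|$.

\emph{Step 3: The Wronskian.} Let $f$ be differentiable at $y$. The image $W$ of $Df(y)$ is an $m$-dimensional space of polynomials. For each small $t$ it contains a $P$ as in \eqref{e:tangent}. This $P$ is nonzero, and its derivatives of orders $0,\dots,m-2$ and $m$ vanish at $t$. So the derivative of the Wronskian of $W$ vanishes at $t$, and the Wronskian is constant. But a basis of $W$ with degrees $d_1<\dots<d_m$ has a Wronskian of degree $\sum_id_i-\binom m2$. Hence $W$ consists of the polynomials of degree less than $m$. Thus the Lipschitz map $Z_0f$ has zero derivative almost everywhere, so it is constant. The lemma follows from \eqref{e:graph}.
\end{proof}

\begin{definition}\label{d:regular}
A finite measure $\nu$ on $C^n([-1,1])$ is \emph{$\delta$-regular} if:
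\begin{enumerate}
\item[(R1)] $|Q^{(n)}|\le\delta(|J_0Q|+|Z_0Q|)$ on $[-1,1]$ for $\nu$-a.e.\ $Q$;
\item[(R2)] $|J_0\nu-\LL^m|(\{|y|<3\})\le\delta$;
\item[(R3)] there is a flow $(\nu,A,\vv)$ in $\BB_1$ with $\ee(\BB_1)\le\delta$ and
\[
(\nu\otimes\LL^1)\{(Q,t)\notin A:|J_0Q|<3,\ c_Q(t)\in\BB_1\}\le\delta.
\]
\end{enumerate}
\end{definition}

Let $\delta$ be small, let $Q$ satisfy (R1), and suppose that $c_Q$ meets $\BB_1$. Then $|J_0Q|\le C(1+|Z_0Q|)$, so $|Q^{(n)}|\le C\delta(1+|Z_0Q|)$. Assume also that $|Z_0Q|\ge1$. For every interval $H\subset[-1,1]$, with $M:=\sup_H|v_Q|$, we then have
\begin{equation}\label{e:poly}
\begin{gathered}
M\ge c|Z_0Q||H|^{k-1},\qquad|H|\sup_H|v_Q'|\le CM,\qquad|H|M\le C\operatorname*{osc}_HQ^{(m-1)},\\
|\{t\in H:|v_Q(t)|\le\lambda M\}|\le C(\lambda+\delta)^{1/k}|H|\qquad(\lambda>0).
\end{gathered}
\end{equation}
Indeed, let $T$ be the Taylor polynomial of $v_Q$ of degree $k-1$ at the midpoint of $H$. Then $\sup_H|T|\ge c|Z_0Q||H|^{k-1}$, and hence $|v_Q-T|+|H||v_Q'-T'|\le C\delta\sup_H|T|$ on $H$. For polynomials the inequalities are standard, the last being Remez's inequality.

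\begin{proposition}\label{p:flat}
There is $\eps>0$ such that, for every $\eps'>0$, there is $\delta>0$ with the following property. If $\nu$ is $\delta$-regular and
\begin{equation}\label{e:flat}
\nu\{|J_0Q|<3,\ |Z_0Q|>\eps\}\le\eps,
\end{equation}
then $\nu\{|J_0Q|<r_*,\ |Z_0Q-\bar z|>\eps'\}\le\eps'$ for some $\bar z\in\R^k$.
\end{proposition}

\begin{proof}
Let $\nu_j$ be $\delta_j$-regular measures satisfying \eqref{e:flat}, with $\delta_j\to0$. It suffices to prove the conclusion along a subsequence. Put
\[
N(R,\sigma):=\limsup_j|\BB_\sigma\cap\{|\vv_j|>R\}|=\limsup_j\,[\mathbf 1_{\{|v|>R\}}]_j(\BB_\sigma).
\]

\emph{Step 1: The initial bound.} Let $|t|<1$. If $|Z_0Q|\le\eps$ and $|E_tJ_0Q|<1-C\eps$, then $|J_0Q|<3$ and, for large $j$, $c_Q(t)\in\BB_1$. By (R2) and \eqref{e:flat}, these trajectories have mass at least $2^m-C\eps$. Integrating in $t$ and using (R3), we obtain
\begin{equation}\label{e:initial}
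\limsup_j\,[\mathbf 1_{\{|Z_0Q|>\eps\}}]_j(\BB_1)\le C\eps,\qquad\text{and hence}\quad N(1,1)\le C\eps.
\end{equation}

\emph{Step 2: Decay of level sets.} We claim that for every $\kappa>0$ there is $c_\kappa>0$ such that, for $R\ge1$ and $\frac12\le\sigma<\sigma+h\le1$,
\begin{equation}\label{e:DG}
N(R,\sigma+h)\le c_\kappa(h/R)^d\quad\Longrightarrow\quad N(2R,\sigma)\le C\kappa N(R,\sigma+h).
\end{equation}

Let $\lambda>0$ be small, depending on $\kappa$. We first isolate the times at which a trajectory can turn. Let $|Z_0Q|\ge1$, and define the \emph{length} of a time interval to be the integral of $R+|v_Q|$ over it. Divide $[-1,1]$ into consecutive intervals of length $h/8$, the last one possibly shorter. Let $H$ be one of them which meets $c_Q^{-1}(\BB_{\sigma+h/2})$, and let $H^*$ be its union with its two neighbors. In $\BB_1$ the speed of $c_Q$ is at most $R+|v_Q|$, so $c_Q(H^*)\subset\BB_{\sigma+h}$. Put $M:=\sup_{H^*}|v_Q|$, and call $t\in H$ \emph{slow} if $R+|v_Q(t)|\le\lambda M$. Trajectories with $|Z_0Q|<1$ have no slow times.

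If $H$ contains a slow time, then $R\le\lambda M$. By \eqref{e:poly}, we then have $|v_Q|>R$ on at least half of $H^*$, while the slow times of $H$ have measure at most $C(\lambda+\delta_j)^{1/k}|H^*|$. Each $H^*$ lies in a single passage, and these intervals overlap at most three times. Therefore
\begin{equation}\label{e:slow}
\limsup_j\,[\mathbf 1_{\rm slow}]_j(\BB_{\sigma+h/2})\le C\lambda^{1/k}N(R,\sigma+h).
\end{equation}

Now let $t\in H$ not be slow. By \eqref{e:poly} and $|H^*|(R+M)\ge3h/8$, we have $|v_Q'|\le C\lambda^{-2}h^{-1}(R+|v_Q(t)|)^2$ on $H^*$. Consider an interval containing $t$ of length at most $c\lambda^2h$. It lies in $H^*$, and a continuity argument shows that $R+|v_Q|\ge\frac12(R+|v_Q(t)|)$ on it. So throughout this interval
\begin{equation}\label{e:straight}
|v_Q'|\le C\lambda^{-2}h^{-1}(R^2+v_Q^2).
\end{equation}
If $|Z_0Q|<1$, then \eqref{e:straight} holds at all times.

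An \emph{$R$-ball} of radius $s$ is the image of a ball of radius $s$ under $(t,y)\mapsto(t,Ry)$. It has measure $cR^ms^d$. Put $s_*:=c\,\delta_\kappa\lambda^2h/R$ with $c$ small. Let $B$ be an $R$-ball of radius $s\le s_*$ centered in $\BB_\sigma$. Then $B\subset\BB_{\sigma+h/2}$. By the third inequality of \eqref{e:poly}, passages through $B$ have length at most $CRs$. Among the passages through $B$ contained in $A_j$, keep those which contain a time that is not slow. This gives a flow in $B$ which satisfies \eqref{e:straight} and has defect at most
\[
\ee_j':=\ee_j+[\mathbf 1_{\rm slow}]_j.
\]
After dividing all trajectories by $R$, we can apply Proposition \ref{p:straight}. It shows that, if $|\vv_j|\le R$ on half of $B$, then
\begin{equation}\label{e:alt}
|B\cap\{|\vv_j|>2R\}|\le C\kappa|B|\qquad\text{or}\qquad\ee_j'(B)>\delta_\kappa|B|.
\end{equation}

Let $D_j:=\BB_{\sigma+h}\cap\{|\vv_j|>R\}$. Around almost every point of $D_j\cap\BB_\sigma$, take the largest $R$-ball of radius at most $s_*$ in which $D_j$ has density at least $1/2$. If $c_\kappa$ is small and $j$ is large, its radius is less than $s_*/5$. By Vitali's lemma, there are disjoint balls $B_i$ of this kind such that the $5B_i$ cover almost all of $D_j\cap\BB_\sigma$. We have $\sum_i|B_i|\le2|D_j|$, and \eqref{e:alt} holds for every $5B_i$ by maximality. By Vitali's lemma again, those $5B_i$ which satisfy the second alternative cover a set of measure at most $C\delta_\kappa^{-1}\ee_j'(\BB_{\sigma+h/2})$. With \eqref{e:slow}, this gives
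\[
N(2R,\sigma)\le C(\kappa+\delta_\kappa^{-1}\lambda^{1/k})N(R,\sigma+h).
\]
Choosing $\lambda^{1/k}\le\kappa\delta_\kappa$ proves \eqref{e:DG}.

\emph{Step 3: Moments.} Fix $\kappa$ so that the factor $C\kappa$ in \eqref{e:DG} is at most $\kappa_0:=2^{-k(p_0+1)}$, and note that $\kappa_0\le4^{-d}$. If $\eps$ is small, then \eqref{e:initial} and \eqref{e:DG} give by induction $N(2^i,\frac12+2^{-i-1})\le C\eps\kappa_0^i$. Hence
\[
N(R,\tfrac12)\le C\eps R^{-k(p_0+1)}\qquad(R\ge1).
\]
Let $|Z_0Q|>T$ with $T$ large, and let $H$ be a passage through $\BB_{1/2}$ during which $c_Q$ meets $\BB_{1/3}$. Then $|H|(1+\sup_H|v_Q|)\ge1/6$. By \eqref{e:poly}, $\sup_H|v_Q|\ge cT^{1/k}$, and $|v_Q|>c'T^{1/k}$ on half of $H$. Therefore
\begin{equation}\label{e:tail}
\limsup_j\,[\mathbf 1_{\{|Z_0Q|>T\}}]_j(\BB_{1/3})\le2N(c'T^{1/k},\tfrac12)\le C\eps T^{-p_0-1}.
\end{equation}

Consider the images of $(\nu_j\otimes\LL^1)\restr A_j$ under $(Q,t)\mapsto(c_Q(t),Z_tQ)$, restricted to $\BB_{1/3}\times\R^k$. By (R3) and \eqref{e:tail}, a subsequence converges narrowly to a measure $\Gamma=\Gamma_w\otimes\LL$, where the $\Gamma_w$ are probability measures in $z=(z_0,\dots,z_{k-1})$. By \eqref{e:initial} and \eqref{e:tail}, $\int|z|^{p_0}\,d\Gamma\le C\eps$. Write $\langle\cdot\rangle$ for averages with respect to $\Gamma_w$, and set $z_k:=0$. By \eqref{e:transport} and (R1),
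\begin{equation}\label{e:kinetic}
X\langle\phi\rangle+Y\langle z_0\phi\rangle=\sum_{i<k}\langle z_{i+1}\partial_{z_i}\phi\rangle
\end{equation}
for $\phi\in C_c^1(\R^k)$. By the moment bound, this extends to polynomials $\phi$ of degree at most $2$.

\emph{Step 4: The limit has a single velocity.} Let $w$ be a Lebesgue point of $w\mapsto\Gamma_w$ for the narrow topology, and let $\kappa>0$ be arbitrary. Choose $T$ large, then a small ball $B$ around $w$, then $j$ large. The trajectories with $|Z_0Q|>T$ then occupy mass at most $\frac12\delta_\kappa|B|$ in $B$. The others satisfy $|v_Q'|\le CT$, so Proposition \ref{p:straight} applies to them in $B$. Let $j\to\infty$ and shrink $B$. We get $\inf_\zeta\int|\Phi(z_0)-\zeta|\,d\Gamma_w\le\kappa$. As $\kappa$ is arbitrary, $z_0$ is $\Gamma_w$-a.e.\ constant.

\emph{Step 5: Conclusion.} Take $\phi=1$ and $\phi=z_i$ in \eqref{e:kinetic}. By Step 4, the functions $a_i:=\langle z_i\rangle$ solve \eqref{e:system}. For small $\eps$, Lemma \ref{l:liouville} gives $a=Z_t\bar Q$ on $\BB_{r_*}$. Suppose that $z_i=a_i$ holds $\Gamma$-a.e.\ above $\BB_{r_*}$. Then \eqref{e:kinetic} with $\phi=z_iz_{i+1}$ gives $\langle z_{i+1}^2\rangle=a_{i+1}^2$, so $z_{i+1}=a_{i+1}$ there as well. By induction, $z=Z_t\bar Q$ holds $\Gamma$-a.e.\ above $\BB_{r_*}$.

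Put $\bar z:=Z_0\bar Q$, and let $\eps'\le1$ and $\tau$ be small. As $j\to\infty$, the trajectories with $|Z_0Q-\bar z|\le\eps'$ occupy asymptotically all of $(-\tau,\tau)\times\{|y|<r_*-C\tau\}$. Those which meet this set satisfy $|J_0Q|<r_*$ and spend time at most $2\tau$ in it. Letting $\tau\to0$, we find
\[
\liminf_j\nu_j\{|J_0Q|<r_*,\ |Z_0Q-\bar z|\le\eps'\}\ge(2r_*)^m.
\]
Together with (R2), this proves the proposition.
\end{proof}

\section{Besicovitch--Federer Projection Theorem along a Curve}\label{s:end}

We use the following form of the differentiation theorem.

\begin{lemma}\label{l:diff}
Let $\lambda$ be a finite measure on $\R^m$ whose absolutely continuous part has density $f$. Let $\mathcal R_s$ be boxes centered at $0$ whose diameters tend to $0$ as $s\to0$. Then
\[
\sup_{0<r\le1}\frac{|\lambda-f(y)\LL^m|(y+r\mathcal R_s)}{|r\mathcal R_s|}\longrightarrow0\qquad\text{locally in Lebesgue measure}.
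\]
\end{lemma}

\begin{proof}
This is clear if $\lambda$ is the sum of a continuous density and a measure carried by a compact null set. Such measures are dense in total variation. The maximal operator of the dilates of a box is of weak type $(1,1)$, with a constant independent of the box. The lemma follows.
\end{proof}

\begin{proposition}\label{p:graph}
If $\bmu(\mathcal A(\mu))>0$, then $\mu$ gives positive mass to a countably $m$-rectifiable set.
\end{proposition}

\begin{proof}
Let $\eps$ and $r_*$ be as in Section \ref{s:flat}. We choose small constants in the order $\eps_1$, $\eps'$, $\delta$, $\delta_1$, where $\delta$ is given by Proposition \ref{p:flat}. All of them depend only on $n$.

\emph{Step 1: Good pairs.} By \eqref{e:local}, we may restrict $\mu$ to a suitable ball from a countable base and assume that, for some $M$, the set
\[
G:=\{(x,t)\in\mathcal A(\mu):\ \mu_{c(x,t)}(\{x\})\ge1-\delta_1,\ 0<g(c(x,t))\le M\}
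\]
has positive measure. The map $c$ is injective on $G$. By the density theorem, there is $s_1>0$ such that
\[
G':=\{(x,t)\in G:\ |H\setminus G^x|\le\delta_1|H|\text{ for all intervals }H\ni t\text{ with }|H|\le2s_1\}
\]
has positive measure. Let $\rho$ and $\rho'$ be the densities of $c(\bmu\restr G)$ and $c(\bmu\restr G')$; both are at most $M$. At almost every $(x,t)\in G'$, injectivity gives
\[
\Theta(x,t):=\rho(c(x,t))=\rho'(c(x,t)),\qquad(1-\delta_1)\,g\circ c\le\Theta\le g\circ c.
\]

Let $0<s<s_1$ and $r_0:=C_1s^m$, where $C_1$ is a large constant depending on $\eps_1$, $\gamma$ and $\operatorname{spt}\mu$. Put
\[
\mathcal R(x,t,r):=J_tx+\{y:|y_i|<rs^{i-m}\text{ for }1\le i\le m\}.
\]
The diameter of $\mathcal R(x,t,r_0)$ tends to $0$ with $s$. Let $G''$ be the set of $(x,t)\in G'$ such that, for all $r\le r_0$, writing $\Theta=\Theta(x,t)$ and $\mathcal R=\mathcal R(x,t,r)$,
\begin{gather}
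|J_t\mu-g(c(x,t))\LL^m|(\mathcal R)+\int_{\mathcal R}|\rho'(t,y)-\Theta|\,dy\le\delta_1\Theta|\mathcal R|,\label{e:a}\\
\fint_{t-s}^{t+s}\fint_{\mathcal R(x,t',r)}\bigl(|\rho(t',y)-\Theta|+|\rho'(t',y)-\Theta|\bigr)\,dy\,dt'\le\delta_1\Theta.\label{e:b}
\end{gather}
We claim that $\bmu(G'\setminus G'')\to0$ as $s\to0$. For \eqref{e:a}, apply Lemma \ref{l:diff} at almost every time. For \eqref{e:b}, let $\Delta_s(x,t')$ be the supremum over $r\le r_0$ of the inner average, with $\Theta(x,t')$ in place of $\Theta$. It is at most $2M$, and it tends to $0$ in $L^1(\bmu\restr G')$ by the same lemma. The left-hand side of \eqref{e:b} is at most
\[
\fint_{t-s}^{t+s}\Bigl(\mathbf 1_{G'}(x,t')\bigl(\Delta_s(x,t')+2|\Theta(x,t')-\Theta(x,t)|\bigr)+2M\mathbf 1_{(G')^c}(x,t')\Bigr)dt'.
\]
This tends to $0$ in $L^1(\bmu\restr G')$, by Fubini's theorem and differentiation in $t$. The claim follows.

\emph{Step 2: The rescalings are regular.} Let $(x,t)\in G''$ and $r\le r_0/3$. Let $\nu_{x,r}$ be the image of $\mu$ under
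\[
x'\longmapsto r^{-1}P_{x'-x}(t+s\,\cdot),
\]
divided by $2^{-m}\Theta|\mathcal R(x,t,r)|$. We check that $\nu_{x,r}$ is $\delta$-regular if $s$ and $\delta_1$ are small. Condition (R1) follows from \eqref{e:ode} and Gronwall's inequality, and (R2) follows from \eqref{e:a}.

For (R3), transfer $G$ and $G'$ to the new variables. Let $A$ consist of the passages through $\BB_1$ in which the times outside $G$ form a fraction at most $\sqrt{\delta_1}$. Since $c$ is injective on $G$, there is a Borel function $\vv$ with $\vv(c_Q(\tau))=v_Q(\tau)$ for $(Q,\tau)\in G$. Every passage which meets $G'$ belongs to $A$. Hence $[\mathbf 1_G]$ lies between the rescalings of $\rho'$ and $\rho$, while $[\mathbf 1_{G^c}](\BB_1)\le2\sqrt{\delta_1}\,[\mathbf 1_G](\BB_1)$. By \eqref{e:b}, the defect is $O(\sqrt{\delta_1})$.

For a point of $G'_t$, the discarded passages have total duration at most $2\sqrt{\delta_1}$. By \eqref{e:a}, the points outside $G'_t$ with $|J_0Q|<3$ have $\nu_{x,r}$-mass $O(\delta_1)$. This proves (R3).

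\emph{Step 3: Choice of a time.} Fix $s$ small. Then fix a typical $t$ such that $\mu(G''_t)>0$ and the ratio $\mu(G'_t\setminus G''_t)/\mu(G''_t)$ is small. We use on $\R^n$ the linear coordinates
\[
Jx:=J_0\bigl(P_x(t+s\,\cdot)\bigr),\qquad Zx:=Z_0\bigl(P_x(t+s\,\cdot)\bigr).
\]
Put $\CC(x,r):=\{x':|Jx'-Jx|<r\}=J_t^{-1}\mathcal R(x,t,r)$. For $x\in G''_t$ and $r\le r_0$, \eqref{e:a} gives
\begin{equation}\label{e:mass}
\mu(\CC(x,r))=(1+O(\delta_1))\,\Theta(x,t)|\mathcal R(x,t,r)|,\qquad\mu(\CC(x,r)\setminus G'_t)\le C\delta_1\mu(\CC(x,r)).
\end{equation}
Apply the weak type inequality for centered cubes, with respect to $J\mu$, to the measure $J(\mu\restr(G'_t\setminus G''_t))$. It yields a set $E\subset G''_t$ with $\mu(E)>0$ such that
\begin{equation}\label{e:dense}
\mu(\CC(x,r)\cap G''_t)\ge\tfrac12\mu(\CC(x,r))\qquad(x\in E,\ r\le r_0).
\end{equation}
By the differentiation theorem, we may also assume that, for $x\in E$, the normalized restrictions of $\mu$ to $\CC(x,r)$ converge weakly to $\mu_{c(x,t)}$ as $r\to0$.

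\emph{Step 4: Iteration.} Fix $x\in E$ and put $r_i:=(r_*/8)^ir_0$. We construct $z_i\in\R^k$ such that
\begin{equation}\label{e:ind}
\mu\bigl(\CC(x,r_i)\cap\{|Z-z_i|>\eps_1r_i\}\bigr)\le\eps_1\mu(\CC(x,r_i)).
\end{equation}
We have $|Z|=O(s^m)$ on $\operatorname{spt}\mu$. So $z_0=0$ works, by the choice of $C_1$.

Assume \eqref{e:ind} for some $i$. By \eqref{e:mass} and \eqref{e:dense}, if $\eps_1$ is small, there is a point
\[
x'\in G''_t\cap\CC(x,r_{i+1})\qquad\text{with}\quad|Zx'-z_i|\le\eps_1r_i.
\]
We rescale around $x'$, since we do not yet know that $Zx$ is close to $z_i$. The inclusions $\CC(x,r_i/2)\subset\CC(x',3r_i/4)\subset\CC(x,r_i)$ and \eqref{e:mass} show that $\Theta(x',t)\simeq\Theta(x,t)$. Hence, for small $\eps_1$, the measure $\nu_{x',r_i/4}$ satisfies \eqref{e:flat}. It is $\delta$-regular by Step 2. Since $\CC(x,r_{i+1})\subset\CC(x',r_*r_i/4)$, Proposition \ref{p:flat} gives \eqref{e:ind} for $i+1$, provided that $\eps'$ is small in terms of $\eps_1$ and $r_*$.

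By \eqref{e:mass}, some point of $\CC(x,r_{i+1})$ lies outside the exceptional sets in \eqref{e:ind} for both $i$ and $i+1$. So $|z_{i+1}-z_i|\le2\eps_1r_i$, and the sequence $(z_i)$ converges. Its limit is $Zx$, because $\mu_{c(x,t)}(\{x\})\ge1-\delta_1>\eps_1$. Therefore
\begin{equation}\label{e:final}
\mu\bigl(\CC(x,r_i)\cap\{|Z-Zx|>r_i\}\bigr)\le\eps_1\mu(\CC(x,r_i))\qquad(x\in E,\ i\ge0).
\end{equation}

\emph{Step 5: A Lipschitz graph.} The map $J$ is injective on $E$. Let $x_1,x_2\in E$ with $r_{i+1}<2|Jx_1-Jx_2|\le r_i$. The intersection of $\CC(x_1,r_i)$ and $\CC(x_2,r_i)$ contains both $\CC(x_1,r_i/2)$ and $\CC(x_2,r_i/2)$. By \eqref{e:mass}, it carries a fraction at least $2^{-m-1}$ of the mass of each of the two cylinders. By \eqref{e:final}, it contains a point whose $Z$-coordinate is within $r_i$ of both $Zx_1$ and $Zx_2$. Thus
\[
|Zx_1-Zx_2|\le2r_i\le32\,r_*^{-1}|Jx_1-Jx_2|.
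\]
Hence $E$ is covered by finitely many Lipschitz graphs over $\R^m$.
\end{proof}

For the rectifiable part we need one elementary fact.

\begin{lemma}\label{l:isolated}
For every $m$-plane $W\subset\R^n$, the times $t$ at which $J_t|_W$ is not invertible have no accumulation point in $I$.
\end{lemma}

\begin{proof}
Fix $t_0\in I$. By nondegeneracy, $W$ has a basis $x_1,\dots,x_m$ such that the $P_{x_i}$ vanish at $t_0$ to distinct orders $d_i\le n-1$. By Taylor's formula, their Wronskian equals $(b+o(1))(t-t_0)^{\sum_id_i-\binom m2}$. Here $b$ is a nonzero multiple of the Vandermonde determinant of the $d_i$, so $b\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
Take a countably $m$-rectifiable Borel set of maximal $\mu$-measure, and decompose $\mu$ on it with respect to $\HH^m$. This gives a Borel partition $\R^n=R\cup N\cup U$ such that $\mu\restr R=\mu_r$, $\HH^m(N)=0$, and $\mu\restr U$ vanishes on all countably $m$-rectifiable sets. By \eqref{e:local}, we may treat the three parts separately.

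The set $\mathcal A(\mu\restr U)$ is null by Proposition \ref{p:graph}. The set $\mathcal A(\mu\restr N)$ is null because all projections of $\mu\restr N$ are singular. By Lemma \ref{l:isolated} and Fubini's theorem, for a.e.\ $t$ the map $J_t$ is invertible on the approximate tangent plane of $R$ at $\mu_r$-a.e.\ point. For such $t$, the set $R$ splits, up to a null set, into countably many pieces on which $J_t$ is bi-Lipschitz. So $J_t\mu_r\ll\LL^m$, and the conditional measures of $\mu_r$ are atomic. Thus $\mathcal A(\mu)=R\times I$ up to a $\bmu$-null set, which is (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:measures}]
If $\mu$ is concentrated on a purely $m$-unrectifiable set, then $\mu_r=0$. By (ii) and the atomicity hypothesis, $(\pi_t\mu)^a=0$ for a.e.\ $t\in\Sigma$. Injectivity then follows from (i).

Conversely, choose distinct times $t_i\in\Sigma$ converging in $I$, and $\HH^m$-null Borel sets $N_i$ carrying $\pi_{t_i}\mu$. Then $\mu$ is concentrated on $\bigcap_i\pi_{t_i}^{-1}(N_i)$. This set is purely $m$-unrectifiable, by Lemma \ref{l:isolated} and the area formula.
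\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sets}]
Let $\mu=\HH^m\restr E$. By \cite[2.10.11]{Fed}, almost every fiber of $\pi_t$ meets $E$ in a finite set, so Corollary \ref{c:measures} applies. If $E$ is purely $m$-unrectifiable, then for a.e.\ $t$ there is a null set $N_t\subset V(t)$ with $\HH^m(E\setminus\pi_t^{-1}N_t)=0$. Hence $\HH^m(\pi_tE)=0$. Otherwise $\mu_r\ne0$, and (ii) gives $(\pi_t\mu)^a\ne0$ for a.e.\ $t$. Hence $\HH^m(\pi_tE)>0$.
\end{proof}

\end{document}
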